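\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\def\proof{{\sc Proof. }}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Re{\mathop{\rm Re}}
\def\tr{\mathop{\rm tr}}
\def\Mat{{\rm Mat}}
\def\Box{\square}

\title{A superlinear bound in the Hurwitz problem\\ and bundles of circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small Suppose that $(x_1^2+\cdots+x_n^2)(y_1^2+\cdots+y_n^2)$ is written as a
sum of $N$ squares of real bilinear forms. We prove that $N\ge\frac13 n^{5/4}$.
To our knowledge, this is the first superlinear lower bound for real
coefficients in this problem, which Hurwitz posed in 1898. As an application,
we restrict the set of circles in a rectifiable bundle that can meet at a
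second point.}

\section*{Introduction}

All coefficients are real unless we say otherwise. Straight lines are counted
as circles passing through $\infty$.

A bilinear map $f:\R^r\times\R^s\to\R^N$ is called a {\em normed pairing of size
$[r,s,N]$} if $|f(x,y)|=|x|\,|y|$. In coordinates, this is an identity
$$(x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=f_1^2+\cdots+f_N^2.$$
Hurwitz \cite{Hu1} asked which sizes occur. The least possible $N$ is denoted
by $r*s$. Clearly $\max(r,s)\le r*s\le rs$.

This question lies behind the problem of rectification of circles. By theorems
of Khovanskii \cite{Kh} and Izadi \cite{Iz}, a sufficiently rich bundle of circles
through the origin of $\R^2$ or $\R^3$ can be straightened only if its circles
have a second common point. Timorin \cite{T1} found that quaternionic
multiplication produces other bundles in $\R^4$, classified them, and asked what
happens in higher dimensions. In \cite{T2} he showed that any normed pairing can
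play the role of the quaternions: the map $f(x,y)/|x|^2$ takes lines to
circles. Conversely, rectifiable bundles give rise to normed pairings, and these
always have $N\ge r+s-1$.

This is the range that the known methods do not reach. Hurwitz \cite{Hu2} and
Radon \cite{Ra} settled the case $N=s$. The general lower bounds go back to Hopf
\cite{Ho} and Stiefel \cite{St} and are topological. They rule out bilinear maps
without zero divisors, either of the given size or of a size derived from it by
the method of hidden maps \cite{La,Yiu}; see \cite{Sh} for a survey.
Multiplication of polynomials has no zero divisors and has $N=r+s-1$, so these
methods stop there. For $n*n$ they give $(2-o(1))n$, and we are not aware of any
better asymptotic bound.

Hrube\v s, Wigderson and Yehudayoff \cite{HWY1} drew attention to the growth of
$N$ for $r=s=n$. They showed that a lower bound $n^{1+\varepsilon}$ for {\em
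complex} coefficients would imply an exponential lower bound for noncommutative
circuits computing the permanent. For {\em integer} coefficients they proved a
lower bound of order $n^{6/5}$ \cite{HWY2}. In that case each product $x_iy_j$
occurs in exactly one of the forms $f_k$, and the problem is combinatorial.
In the other direction, Hrube\v s \cite{Hr} constructed identities with
$N=O(n^{1.62})$.

We will prove that
$$r*s\ge\frac13\, r^{3/4}s^{1/2}\quad (r\le s),\qquad\mbox{in particular,}\qquad
n*n\ge\frac13\, n^{5/4}.$$
Thus $n*n$ grows faster than any linear function. The exponent also improves the
one known for integer coefficients. The proof uses positivity, so it does not
apply to complex coefficients and gives no circuit lower bound.

The proof contains no topology. We form a certain product of seven coefficient
matrices of the pairing and estimate its norm in two ways. A sign symmetry
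forces the norm to be small, and a small value of $N$ forces it to be large.
The description of a pairing by its Gram operator is standard, see e.g.\
\cite{Pa}. The general idea of restricting the dimension by computing a
contraction of the multiplication tensor in two ways occurs in Rost's proof
\cite{Ro} of the $1,2,4,8$ theorem.

Section 1 explains the relation between bundles of circles and normed pairings.
It is needed only for the geometric application. Section 2 collects the matrix
identities satisfied by a pairing. In Section 3 we introduce the product of
seven matrices and use the sign symmetry. The two estimates of its norm are
obtained in Section 4. In Section 5 we compare them and draw the consequences.

\section{Bundles of circles and normed pairings}

Let $m\ge2$, and let $\Phi:(\R^m,0)\to(\R^N,0)$ be a germ of an analytic
immersion that takes every line through 0 to a circle. We call the family of
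these circles a {\em rectifiable bundle of dimension $m$} in $\R^N$.
Identify $\R^m$ with its image under $d_0\Phi$. Then $\Phi(x)=x+\Gamma(x)+\cdots$,
where $\Gamma$ is a homogeneous quadratic map. The following criterion is due to
Timorin; see \cite[Sections 1 and 2]{T1} for $N=m$ and
\cite[Sections 2 and 3]{T2} in general.

\begin{thm}
\label{crit}
A homogeneous quadratic map $\Gamma:\R^m\to\R^N$ comes from a rectifiable bundle
if and only if the polynomials $(\Gamma(x),x)$ and $(\Gamma(x),\Gamma(x))$ are
divisible by $(x,x)$.
\end{thm}

For a point $P\ne0$ of $\R^N\cup\{\infty\}$, let $L_P$ consist of 0 and the
tangent vectors at 0 to those circles of the bundle that pass through $P$. The
theorems of Khovanskii and Izadi say that for $m=N\le3$ there is a point $P$
with $L_P=\R^m$. The next statement is a version of the construction of hidden
maps \cite{La,Yiu}.

\begin{prop}
\label{hidden}
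The set $L_P$ is a vector subspace. If its dimension $d$ is positive, then there
is a normed pairing of size $[m-d+1,d,N]$.
\end{prop}

\proof If $P$ is finite, apply the inversion with center $P$ that fixes 0.
So we can assume that $P=\infty$. Write $(\Gamma(x),x)=\ell(x)(x,x)$ and put
$\Gamma_0(x)=\Gamma(x)-\ell(x)x$. By Theorem \ref{crit},
$$(\Gamma_0(x),x)=0,\qquad |\Gamma_0(x)|^2=\mu(x)|x|^2,$$
where $\mu$ is a nonnegative quadratic form. The circle tangent to $x$ is a
straight line exactly when $\Gamma_0(x)=0$. Hence $L_P$ is the kernel of $\mu$.

Let $w$ lie in the orthogonal complement of $L_P$ in $\R^m$, and let $y\in L_P$.
Then $\Gamma_0(w+y)=\Gamma_0(w)+B(w,y)$ with $B$ bilinear. The terms of degree 2
in $y$ in the two identities above give $(B(w,y),y)=0$ and
$|B(w,y)|^2=\mu(w)|y|^2$. Therefore, for $t\in\R$,
$$|ty+B(w,y)|^2=(t^2+\mu(w))\,|y|^2.$$
The first factor on the right is a positive definite form in $m-d+1$ variables.
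$\Box$

{\sc Example.} Let $f$ be a normed pairing of size $[m-d,d,N']$. For $x=(w,y)$ put
$$\Gamma(x)=(0,\ f(w,y),\ |w|^2)\in\R^m\oplus\R^{N'}\oplus\R.$$
Then $(\Gamma(x),x)=0$ and $|\Gamma(x)|^2=|w|^2|x|^2$. We obtain a rectifiable
bundle with $\dim L_\infty=d$. Thus, for $0<d<m$, the least dimension of a space
containing such a bundle lies between $(m-d)*d$ and $(m-d)*d+m+1$.

\section{The matrices of a normed pairing}

For matrices of the same shape, put $(A,B)=\tr(A^TB)$. We extend this product to
complex matrices bilinearly and write $|A|^2=(A,\bar A)$. For finite families of
matrices, products and squared norms are summed over the family. Denote by
$\Mat$ the space of real $r\times s$ matrices. The entries of $M\in\Mat$ are
written $M(i,a)$, and the entries of an operator $G$ on $\Mat$ are written
$G(ia,jb)$. The letter $E$ always runs over the $rs$ matrix units of $\Mat$.
Until Section 5 we do not assume that $r\le s$, and we put $n=\max(r,s)$.

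Fix a normed pairing $f$ of size $[r,s,N]$. Its components are $f_k(x,y)=x^TZ_ky$
with $Z_k\in\Mat$. After a rotation of $\R^N$, the matrices $Z_k$ become pairwise
orthogonal. Deleting those that vanish can only decrease $N$. So we assume that
$$(Z_k,Z_l)=\lambda_k\delta_{kl},\qquad\lambda_k>0.$$
In Sections 2--4, the indices $k,l,m,p,q$ run from 1 to $N$.

The {\em Gram operator} of $f$ is the nonnegative operator on $\Mat$ given by
$$G(M)=\sum_k(Z_k,M)Z_k,\qquad G(ia,jb)=\sum_kZ_k(i,a)Z_k(j,b).$$
Its nonzero eigenvalues are the numbers $\lambda_k$. Polarizing the identity
$|f(x,y)|^2=|x|^2|y|^2$ in $x$ and in $y$, we get
\begin{equation}
\label{H}
G(ia,jb)+G(ib,ja)=2\delta_{ij}\delta_{ab}.
\end{equation}

\begin{lemma}
\label{ident}
For $M\in\Mat$ and any $r\times r$ matrix $S$, we have
\begin{gather}
\sum_kZ_kM^TZ_k=2M-G(M),\qquad \sum_kZ_k^TZ_pZ_k^T=(2-\lambda_p)Z_p^T,
\label{short}\\
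\sum_kZ_k^T(S+S^T)Z_k=2(\tr S)I,\label{sym}\\
\sum_kZ_k^TZ_k=rI,\qquad\sum_kZ_kZ_k^T=sI.\label{unit}
\end{gather}
Moreover, $\sum_k\lambda_k=rs$, all $\lambda_k$ are at most $r$, and $N\ge n$.
\end{lemma}

\proof Multiply (\ref{H}) by $M(j,a)$ and sum over $j,a$. This gives the first
formula in (\ref{short}). The second is its transpose for $M=Z_p$. Multiplying
(\ref{H}) by $S(i,j)$ and summing over $i,j$, we get (\ref{sym}). The case $S=I$
is the first formula in (\ref{unit}), and the second follows by exchanging $x$
and $y$. Taking the trace gives $\sum\lambda_k=rs$.

If $y_1,\dots,y_r$ are the rows of $M$, then
$$(G(M),M)=\Big|\sum_if(e_i,y_i)\Big|^2\le\Big(\sum_i|y_i|\Big)^2\le r|M|^2.$$
Hence $\lambda_k\le r$. Finally, $f$ is injective in either argument when the
other is fixed and nonzero, so $N\ge n$. $\Box$

{\sc Example.} For the pairing with components $x_iy_a$, all $\lambda_k$ equal 1.
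For quaternions they equal 4, and for octonions they equal 8. In general their
mean is $rs/N$, and our task is to bound this mean from above.

\begin{lemma}
\label{bessel}
For a real $r\times r$ matrix $X$ and a real $s\times s$ matrix $Y$,
$$\sum_{p,p'}\frac{(Z_pY,Z_{p'})^2}{\sqrt{\lambda_p\lambda_{p'}}}\le r|Y|^2,\qquad
\sum_{p,p'}\frac{(Z_p,XZ_{p'})^2}{\sqrt{\lambda_p\lambda_{p'}}}\le s|X|^2,$$
$$\Big|\sum_p\tr(Z_pYZ_p^TX)\Big|\le\sqrt{rs}\,|X|\,|Y|.$$
\end{lemma}

\proof By (\ref{unit}), $\sum_p|Z_pY|^2=r|Y|^2$ and $\sum_p|XZ_p|^2=s|X|^2$.
Bessel's inequality gives
$\sum_{p,p'}\lambda_{p'}^{-1}(Z_pY,Z_{p'})^2\le r|Y|^2$. Applying this to $Y^T$,
we get the same bound with $\lambda_p^{-1}$ in place of $\lambda_{p'}^{-1}$.
Since $2(\lambda_p\lambda_{p'})^{-1/2}\le\lambda_p^{-1}+\lambda_{p'}^{-1}$, the
first inequality follows. The second is proved in the same way. The third is the
Cauchy--Schwarz inequality for $\sum_p(X^TZ_p,Z_pY)$. $\Box$

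We will also use the following formula, in which $B_t$ and $C_t$ are complex
matrices of suitable shapes:
\begin{equation}
\label{cut}
\sum_E\Big|\sum_tB_tE^TC_t\Big|^2=\sum_{t,t'}(B_t,\bar B_{t'})(C_t,\bar C_{t'}).
\end{equation}
Both sides are equal to the squared norm of $\sum_tB_t\otimes C_t$. The same
formula holds with $E$ in place of $E^T$.

\section{A product of seven matrices}

Call numbers $g_1,\dots,g_N$ and $h_1,\dots,h_N$ {\em admissible weights} if
$$g_q\in\R,\quad |g_q|\le1,\qquad h_p\in\C,\quad |h_p|\le\lambda_p^{-1/2}.$$
Given such weights, define a trilinear map on $\Mat$ and a family $U=(U_{klm})$
of matrices by
$$W(A,B,C)=\sum_{p,q}h_pg_q\,Z_pA^TZ_qB^TZ_pC^TZ_q,\qquad U_{klm}=W(Z_k,Z_l,Z_m).$$
We are going to compare $|U|^2$ with the three sums
$$T_1=\sum_{E,l,m}|W(E,Z_l,Z_m)|^2,\qquad T_2=\sum_{k,E,m}|W(Z_k,E,Z_m)|^2,$$
$$T_3=\sum_{k,l,E}|W(Z_k,Z_l,E)|^2.$$

Replacing the matrix units by the matrices $Z_k$ amounts to inserting the
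operator $G$. So one might expect $|U|^2$ to exceed these sums by a factor
comparable to the eigenvalues of $G$. This does not happen, because the indices
$p$ and $q$ alternate and the number of arguments of $W$ is odd.

\begin{lemma}
\label{three}
We have $|U|^2\le T_1+T_2+T_3$.
\end{lemma}

\proof Fix a position $(j,b)$. The entry of $W(A,B,C)$ in this position is
$$\sum A(i_1,a_1)B(i_2,a_2)C(i_3,a_3)\,u(i_1,a_2,i_3)\,v(a_1,i_2,a_3),$$
where the sum is over all $i_\nu$ and $a_\nu$, and
\begin{align*}
u(i_1,a_2,i_3)&=\sum_qg_qZ_q(i_1,a_2)Z_q(i_3,b),\\
v(a_1,i_2,a_3)&=\sum_ph_pZ_p(j,a_1)Z_p(i_2,a_3).
\end{align*}
Note that $u$ is real. For operators $P_1,P_2,P_3$ on $\Mat$, denote by
$[P_1,P_2,P_3]$ the sum, over all twelve indices, of
$$u(i_1,a_2,i_3)\,u(i'_1,a'_2,i'_3)\;v(a_1,i_2,a_3)\,\overline{v(a'_1,i'_2,a'_3)}\,
\prod_{\nu=1}^3P_\nu(i_\nu a_\nu,i'_\nu a'_\nu).$$
The contributions of the position $(j,b)$ to $|U|^2$, $T_1$, $T_2$, $T_3$ are
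$[G,G,G]$, $[I,G,G]$, $[G,I,G]$, $[G,G,I]$, respectively.

Put $K=G-I$. By (\ref{H}) and the symmetry of $G$, the entry $K(ia,i'a')$ changes
sign if we exchange $a$ with $a'$, and also if we exchange $i$ with $i'$. The
entries of $I$ are preserved by both exchanges. Suppose that each $P_\nu$ is $I$
or $K$, and exchange $(i_1,a_2,i_3)$ with $(i'_1,a'_2,i'_3)$ in the sum. Each
factor $K$ changes sign, and the product of the other factors is preserved. Hence
$[P_1,P_2,P_3]=0$ whenever $K$ occurs once or three times. Expanding $G=I+K$,
we obtain
$$[G,G,G]=[I,I,I]+[I,K,K]+[K,I,K]+[K,K,I].$$
In the same way $[I,G,G]=[I,I,I]+[I,K,K]$, and similarly for the other two sums.
Therefore,
$$[G,G,G]=[I,G,G]+[G,I,G]+[G,G,I]-2[I,I,I].$$
Since $[I,I,I]\ge0$, summation over $(j,b)$ completes the proof. $\Box$

The sums $T_\nu$ can be estimated in terms of the matrices
$$Y_{qq'}=\sum_kZ_k^TZ_qZ_{q'}^TZ_k,\qquad X_{qq'}=\sum_kZ_kZ_q^TZ_{q'}Z_k^T,$$
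which do not depend on the weights. Put
$$\chi_1=\sum_{q,q'}|Y_{qq'}|^2,\qquad\chi_2=\sum_{q,q'}|X_{qq'}|^2,\qquad
\chi=\max(\chi_1,\chi_2).$$
By the Cauchy--Schwarz inequality, $\sum_{q,q'}|X_{qq'}|\,|Y_{qq'}|\le\chi$.

\begin{prop}
\label{first}
For any admissible weights, $|U|\le\sqrt{3n\chi}+2rs$.
\end{prop}

\proof Directly from the definitions,
\begin{equation}
\label{gram}
\begin{aligned}
\sum_k(Z_pZ_k^TZ_q,\ Z_{p'}Z_k^TZ_{q'})&=(Z_pY_{qq'},Z_{p'}),\\
\sum_l(Z_qZ_l^TZ_p,\ Z_{q'}Z_l^TZ_{p'})&=(Z_p,X_{qq'}Z_{p'}).
\end{aligned}
\end{equation}

We begin with $T_2$. By (\ref{cut}), (\ref{gram}) and the first inequality of
Lemma \ref{bessel},
$$T_2=\sum_{q,q'}g_qg_{q'}\sum_{p,p'}h_p\bar h_{p'}(Z_pY_{qq'},Z_{p'})^2
\le r\chi_1\le n\chi.$$

For $T_1$, formula (\ref{cut}) and the orthogonality of the matrices $Z_p$ give
$$T_1=\sum_p|h_p|^2\lambda_p\sum_{l,m}\Big|\sum_qg_qZ_qZ_l^TZ_pZ_m^TZ_q\Big|^2.$$
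Replace $|h_p|^2\lambda_p$ by its upper bound 1, expand the squares and sum over
$l$ and $m$. By the third inequality of Lemma \ref{bessel},
$$T_1\le\sum_{q,q'}g_qg_{q'}\sum_p\tr(Z_pY_{qq'}Z_p^TX_{qq'}^T)
\le\sqrt{rs}\,\chi\le n\chi.$$

It remains to treat $T_3$. Let $D$ be the linear map that sends $M\in\Mat$ to the
family of matrices
$$D_{kl}(M)=\sum_ph_pZ_pZ_k^TMZ_l^TZ_p.$$
Write $\|\cdot\|$ for the Hilbert--Schmidt norm of a linear map, so that
$\|D\|^2=\sum_E|D(E)|^2$. By (\ref{cut}) and the orthogonality of the
matrices $Z_q$,
$$T_3=\sum_qg_q^2\lambda_q|D(Z_q)|^2\le\sum_q\lambda_q|D(Z_q)|^2=\|DG\|^2.$$
The last equality is seen in an orthonormal eigenbasis of $G$. By (\ref{short}),
$G=2I-L$, where $L(M)=\sum_qZ_qM^TZ_q$. Formulas (\ref{cut}) and (\ref{unit}) give
$$\|D\|^2=rs\sum_p|h_p|^2\lambda_p^2\le(rs)^2.$$
Formulas (\ref{cut}) and (\ref{gram}) give
\begin{align*}
\|DL\|^2&=\sum_{E,k,l}\Big|\sum_{p,q}h_p\,Z_pZ_k^TZ_q\,E^T\,Z_qZ_l^TZ_p\Big|^2\\
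&=\sum_{q,q'}\sum_{p,p'}h_p\bar h_{p'}(Z_pY_{qq'},Z_{p'})(Z_p,X_{qq'}Z_{p'}).
\end{align*}
By the Cauchy--Schwarz inequality and Lemma \ref{bessel}, the inner sum is at most
$\sqrt{rs}\,|X_{qq'}|\,|Y_{qq'}|$ in absolute value. Thus $\|DL\|^2\le n\chi$, and
$T_3\le(\sqrt{n\chi}+2rs)^2$.

Now Lemma \ref{three} yields
$|U|^2\le2n\chi+(\sqrt{n\chi}+2rs)^2\le(\sqrt{3n\chi}+2rs)^2$. $\Box$

\section{Two estimates of the norm}

If we pair $U_{klm}$ with a product of the matrices $Z_k$, $Z_l$, $Z_m$, then
identity (\ref{short}) shortens the resulting trace. We will use two orders of
the factors. The first shows that $\chi$ is in turn bounded by the norms $|U|$.
This allows us to eliminate $\chi$ from Proposition \ref{first}.

\begin{prop}
\label{upper}
For any admissible weights, $|U|\le8n\sqrt{rsN}$.
\end{prop}

\proof Put $R=\sqrt{rsN}$ and $S_{ql}=Z_qZ_l^T$. Consider the real numbers
$\omega_{pm}$ and the entire function $F$ given by
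$$\omega_{pm}=\sum_{q,l}\tr(S_{mp}S_{ql}S_{pm}S_{ql}),\qquad
F(z)=\sum_{p,m}(\lambda_p/\lambda_m)^z\,\omega_{pm}.$$
A cyclic shift under the trace shows that $\omega_{pm}=\omega_{mp}$. So $F$ is
even.

Let us compute $F(0)$. Summing over $p$ and $m$ first, we get
$F(0)=\sum_{q,l}\tr(Y_{ql}^2)$. By (\ref{sym}),
$Y_{ql}+Y_{ql}^T=2\lambda_q\delta_{ql}I$. Hence
$\tr(Y_{ql}^2)+|Y_{ql}|^2=2s\lambda_q^2\delta_{ql}$. Since $\lambda_q\le r$,
$\sum\lambda_q=rs$ and $s\le N$, it follows that
\begin{equation}
\label{chi}
\chi_1=2s\sum_q\lambda_q^2-F(0)\le2r^2sN+|F(0)|.
\end{equation}

Now let $\Re z=1/2$. The weights $g_q=1$, $h_p=\lambda_p^{z-1}$ are admissible.
Pair the corresponding family $U$ with
$$V_{klm}=\lambda_m^{-z}Z_kZ_m^TZ_l.$$
By (\ref{unit}), $|V|^2=rs\sum_m\lambda_m^{-1}|Z_m|^2=R^2$. Summing over $k$ by
means of (\ref{short}), we find
\begin{align*}
(V,U)&=\sum_{k,l,m,p,q}\lambda_p^{z-1}\lambda_m^{-z}
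\tr\big(Z_l^TZ_m\,(Z_k^TZ_pZ_k^T)\,Z_qZ_l^TZ_pZ_m^TZ_q\big)\\
&=\sum_{p,m}(2-\lambda_p)\lambda_p^{z-1}\lambda_m^{-z}\omega_{pm}
=2\sum_{p,m}\lambda_p^{z-1}\lambda_m^{-z}\omega_{pm}-F(z).
\end{align*}
To estimate the last sum, note that $\sum_{q,l}S_{ql}S_{ql}^T=rsI$ by
(\ref{unit}). Therefore,
$$|\omega_{pm}|\le\sum_{q,l}|S_{mp}S_{ql}|\,|S_{pm}S_{ql}|\le rs\,|S_{pm}|^2.$$
As $|S_{pm}|=|S_{mp}|$ and $\sum_m|S_{pm}|^2=r\lambda_p$, we get
$$\sum_{p,m}\frac{|\omega_{pm}|}{\sqrt{\lambda_p\lambda_m}}
\le rs\sum_{p,m}\frac{|S_{pm}|^2}{\lambda_p}=r^2sN.$$
Together with Proposition \ref{first}, this gives
$$|F(z)|\le R\,(\sqrt{3n\chi}+2rs)+2r^2sN$$
on the line $\Re z=1/2$. Since $F$ is even, the same holds on the line
$\Re z=-1/2$. The function $F$ is bounded in the strip between these lines. By
the Hadamard three lines theorem, the estimate holds at $z=0$ as well.

Substitute it in (\ref{chi}). Since $r^2sN\le nR^2$ and $rs\le nR$, we obtain
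$$\chi_1\le R\sqrt{3n\chi}+6nR^2.$$
Transposing all $Z_k$ gives a normed pairing of size $[s,r,N]$. It has the same
$n$ and $R$, while $\chi_1$ and $\chi_2$ are exchanged. So the last inequality
holds for $\chi_2$ too, and hence for $\chi$. Solving it as a quadratic
inequality in $\sqrt\chi$, we get $\chi\le12nR^2$. Now Proposition \ref{first}
gives $|U|\le6nR+2rs\le8nR$ for all admissible weights. $\Box$

The second order of the factors shows that $|U|$ is large when $N$ is small.

\begin{prop}
\label{lower}
Suppose that $\lambda=rs/N>10$. Then there are admissible weights for which
$$|U|\ge2^{-3/2}\lambda^{1/2}(\lambda-4)^2(\lambda-10).$$
\end{prop}

\proof Put $\tau=\lambda/2$, and let $J$ be the set of indices $p$ with
$\lambda_p\ge\tau$. Define
$$g_p=\frac{\tau-2}{\lambda_p-2},\qquad h_p=\frac{g_p}{\sqrt\tau}\qquad(p\in J),$$
and $g_p=h_p=0$ for $p\notin J$. These weights are admissible because the
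function $(t-2)/\sqrt t$ increases.

Pair $U$ with $V_{klm}=Z_kZ_l^TZ_m$. By (\ref{unit}), $|V|=rs$. After a cyclic
shift under the trace, both the sum over $k$ and the sum over $m$ can be computed
by (\ref{short}):
\begin{align*}
(V,U)&=\sum_{k,l,m,p,q}h_pg_q
\tr\big(Z_l\,(Z_k^TZ_pZ_k^T)\,Z_qZ_l^TZ_p\,(Z_m^TZ_qZ_m^T)\big)\\
&=\frac{(\tau-2)^2}{\sqrt\tau}\,\Theta,\qquad\mbox{where}\quad
\Theta=\sum_{p,q\in J}\sum_l(Z_pZ_l^TZ_q,\ Z_qZ_l^TZ_p).
\end{align*}

Let us express $\Theta$ through the operators $L_p(M)=Z_pM^TZ_p$ on $\Mat$. They
are symmetric, and $\sum_pL_p=2I-G$ by (\ref{short}). An operator
$M\mapsto AM^TC$ has trace $(A,C)$, and an operator $M\mapsto AMC$ has trace
$\tr A\cdot\tr C$. Hence
$$\tr L_p=\lambda_p,\qquad\tr(L_pL_q)=\lambda_p^2\delta_{pq},$$
$$\tr(L_pL_lL_q)=(Z_pZ_l^TZ_q,\ Z_qZ_l^TZ_p).$$
Put $B=\sum_{p\in J}L_p$ and $\sigma=\tr(B^2)=\sum_{p\in J}\lambda_p^2$. Then
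$$-\Theta=\tr(BGB)-2\sigma,\qquad
-\tr(BG)=\sum_{p\in J}\lambda_p(\lambda_p-2)\ge\Big(1-\frac4\lambda\Big)\sigma.$$
The operator $G$ is nonnegative and has trace $rs$. So the Cauchy--Schwarz
inequality gives $\tr(BGB)\ge(\tr BG)^2/(rs)$.

The number $2\lambda\lambda_p-\lambda^2$ never exceeds $\lambda_p^2$, and it is
negative for $p\notin J$. Summing over all $p$, we see that
$\sigma\ge2\lambda rs-\lambda^2N=\lambda rs$. Consequently,
$$-\Theta\ge\sigma\left(\Big(1-\frac4\lambda\Big)^2\frac{\sigma}{rs}-2\right)
\ge\sigma(\lambda-10)\ge rs\,\lambda(\lambda-10).$$
It remains to use $|U|\ge|(V,U)|/(rs)$ and
$(\tau-2)^2/\sqrt\tau=2^{-3/2}(\lambda-4)^2/\sqrt\lambda$. $\Box$

\section{The lower bound}

We can now prove the main result.

\begin{thm}
\label{main}
If there is a normed pairing of size $[r,s,N]$ with $r\le s$, then
$$N\ge\frac13\,r^{3/4}s^{1/2}.$$
In particular, $n*n\ge\frac13n^{5/4}$ for all $n$.
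\end{thm}

\proof We can assume that the pairing is normalized as in Section 2. Suppose that
the inequality fails. Then $\lambda=rs/N$ satisfies $\lambda^4>81rs^2$. Since
$N\ge s$, we have $\lambda\le r\le s$. Hence $\lambda^4>81\lambda^3$, that is,
$\lambda>81$.

Compare Propositions \ref{upper} and \ref{lower}. As $\max(r,s)=s$ and
$\sqrt{rsN}=rs/\sqrt\lambda$, they give
$$\lambda(\lambda-4)^2(\lambda-10)\le16\sqrt2\,rs^2.$$
For $\lambda>81$, the left-hand side is greater than $\frac34\lambda^4$, and so
greater than $60rs^2$. This is a contradiction. $\Box$

Neither bilinearity nor the particular ordered field is essential.

\begin{cor}
Over a formally real field, the polynomial
$$(x_1^2+\cdots+x_n^2)(y_1^2+\cdots+y_n^2)$$
is not a sum of fewer than $\frac13n^{5/4}$ squares of polynomials.
\end{cor}

\proof Over such a field, the terms of highest degree in a sum of squares cannot
cancel, and neither can the terms of lowest degree. Applying this to the degrees
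in $x$ and in $y$, we see that the polynomials being squared are bilinear. Their
coefficients satisfy the equations (\ref{H}). By Tarski's transfer principle,
these equations then have a solution over $\R$. $\Box$

{\sc Remark.} With denominators the situation is quite different. By Pfister's
theorem \cite{Pf}, the same polynomial is a sum of fewer than $2n$ squares of
rational functions.

Let us return to circles.

\begin{cor}
\label{circ}
Consider a rectifiable bundle of circles of dimension $m$ in $\R^N$, and a point
$P\ne0$. Then the dimension $d$ of $L_P$ satisfies
$$\min(d,\ m-d+1)\le7N^{4/3}m^{-2/3}.$$
\end{cor}

\proof We can assume that $d>0$. Apply Theorem \ref{main} to the pairing from
Proposition \ref{hidden}. The larger of the numbers $d$ and $m-d+1$ is at least
$m/2$. Hence the smaller one is at most $(3N)^{4/3}(m/2)^{-2/3}$. Finally,
$3^{4/3}2^{2/3}<7$. $\Box$

Thus, if $N=o(m^{5/4})$, every subspace $L_P$ has either dimension $o(m)$ or
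codimension $o(m)$ in $\R^m$. If $N=O(m)$, then $o(m)$ can be replaced by
$O(m^{2/3})$. This is a weak form of the theorems of Khovanskii and Izadi that
holds in high dimensions: once the circles tangent to a subspace of dimension
$\varepsilon m$ meet again, so do the circles tangent to a subspace of dimension
$m-o(m)$.

{\sc Open questions.} What is the order of growth of $n*n$? Theorem \ref{main}
improves on the trivial bound $r*s\ge s$ only when $r$ exceeds a constant times
$s^{2/3}$. Is there, for each $\alpha>0$, an $\varepsilon>0$ such that
$r*s\ge s^{1+\varepsilon}$ for all large $s$ and all $r\ge s^\alpha$? Does a
superlinear bound hold for complex coefficients? Finally, does every rectifiable
bundle with $N=O(m)$ have a point $P$ for which $L_P$ has codimension $o(m)$?

\end{document}
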